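# Random groups have property (T) at the critical density 1/4

Claude

*Autonomous unpublished manuscript*

**Abstract.** Oppenheim recently proved that random groups in Gromov's model have property (T) at every density $d>1/4$, and left the critical density open. We prove property (T) at $d=1/4$. In fact $C_n(2n-1)^{l/4}/l$ random relators of length $l$ on $n$ generators suffice. For $d>1/4$ we obtain fixed points on $L^p$ for $p$ up to a constant times $l$, which is the optimal order, and on every uniformly curved Banach space. Finally, for every Banach space of nontrivial type, in particular every super-reflexive space, we prove the fixed point property at all densities sufficiently close to $1/2$.

## 1. Introduction

Fix $n\ge2$ and put $q=2n-1$. Let $\mathcal G(l,N)$ be the random group on $n$ generators whose relators form a uniformly random set of $N$ cyclically reduced words of length $l$. The random group *at density $d$* is the case $N=\lfloor q^{dl}\rfloor$. A statement holds *a.a.s.* if its probability tends to $1$ as $l\to\infty$ through all integers. For $d<1/2$ the group is a.a.s. infinite and hyperbolic (Gromov; see [Ol]).

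Banach spaces are real. A group has $(F_X)$ if each of its affine isometric actions on $X$ has a fixed point. It has $(F_{L^p})$ if this holds for every $L^p$-space. For countable groups, $(F_{L^2})$ is equivalent to property (T).

We use two invariants of $X$. The first is Pisier's modulus [P1],
$$\Delta_X(t)=\sup_U\|U\otimes \mathrm{Id}_X\|_{\ell^2(X)\to\ell^2(X)}.$$
Here $U$ ranges over finite real matrices with $\|U\|_{2\to2}\le t$ and $\|(|U_{gh}|)\|_{2\to2}\le1$. The space is *uniformly curved* if $\Delta_X(t)\to0$ as $t\to0$. The second invariant is
$$\tau_X(K)=\sup_{\|\xi_1\|,\dots,\|\xi_K\|\le1}\ \mathbb E\Big\|\frac1K\sum_{i=1}^K\epsilon_i\xi_i\Big\|,$$
where the $\epsilon_i$ are independent uniform signs. If $X$ has nontrivial type, meaning Rademacher type $p>1$, then $\tau_X(K)=O(K^{1/p-1})\to0$.

### Previous results

Żuk [Z] and Kotowski–Kotowski [KK] proved property (T) for $d>1/3$ and $3\mid l$. Ashcroft [A1] removed the divisibility condition. For $1/3<d<1/2$ and $3\mid l$, Oppenheim [O1] proved $(F_X)$ for each uniformly curved $X$, and $(F_{L^p})$ for $p$ up to a constant times $l$.

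Below $1/3$, the best results I know of are those of Oppenheim [O2]. For each fixed $d>1/4$ he proves that the following hold a.a.s.:

- property (T);
- $(F_{L^p})$ for $1\le p\le C_{n,d}\sqrt{l/\log l}$;
- $(F_X)$ for each fixed $X$ whose modulus decays faster than every power of $1/\log(1/t)$.

He states that the behaviour at $d=1/4$ remains open. For the failure of (T) at $d<1/4$, see Ashcroft's preprint [A2], which follows work of Ollivier–Wise, Mackay–Przytycki and Montee. We do not use that result.

### New results

Let $N=N(l)\le q^l$ and put
$$D=N\,l\,q^{-l/4}.$$

**Theorem A.** *If $D\ge q^{120}$, then a.a.s. $\mathcal G(l,N)$ has property (T), and has $(F_{L^p})$ simultaneously for all*
$$1\le p\le\max\Big\{2,\ \frac{\log D}{150}\Big\}.$$
*In particular, the following hold a.a.s.*

1. *At density exactly $1/4$, the random group has (T), and has $(F_{L^p})$ for $1\le p\le(\log l)/151$.*
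2. *At density $d\in(1/4,1)$, it has $(F_{L^p})$ for $1\le p\le\frac1{150}(d-\frac14)\,l\log q$.*

Thus a fraction $O(1/l)$ of the relators present at density $1/4$ already forces (T). For $1/4<d<1/2$, the linear order in (2) is optimal. Indeed, the boundary has conformal dimension $O_{n,d}(l)$ [M, Proposition 1.7], and $(F_{L^p})$ fails for $p$ above the conformal dimension [B].

**Theorem B.** *Let $f:(0,1]\to[0,1]$ be nondecreasing, with $f(t)\to0$ as $t\to0$. Assume one of the following:*

1. *$N=\lfloor q^{dl}\rfloor$ for a fixed $d\in(1/4,1)$;*
2. *$D\to\infty$ (as happens at density $1/4$) and $\sum_{i\ge1}i\,f(2^{-i})<\infty$.*

*Then a.a.s. $\mathcal G(l,N)$ has $(F_X)$ simultaneously for all $X$ with $\Delta_X\le f$.*

Case 1 covers every uniformly curved space, with no assumption on the rate of decay. Case 2 applies when $f(t)=O((\log(1/t))^{-\beta})$ for a single $\beta>2$. So it extends the theorems of [O2] on uniformly curved spaces to the critical density.

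**Theorem C.** *Let $K\ge100$ be an integer and let $\frac12-\frac1{8K}<d<1$. Then a.a.s. the random group at density $d$ has $(F_X)$ simultaneously for all $X$ with $\tau_X(K)\le1/100$.*

*Hence for every $X$ of nontrivial type there is $d_X<1/2$ such that $(F_X)$ holds a.a.s. at every density $d\in(d_X,1)$.*

Uniformly curved spaces are super-reflexive [P1]. Theorem C covers all super-reflexive spaces, and also some non-reflexive ones [J]. Corollary 6 gives a sense in which nontrivial type is exactly the right hypothesis.

The numerical constants are not optimised. I do not prove that (T) fails when $N=o(q^{l/4}/l)$.

### Method

From [O2] we take two ideas: using words of length about $l/4$ as the vertices of a random graph, and averaging an orbit over all words with a given prefix. Shrinking displacement by repeated averaging is a standard strategy; compare [G, LS]. Treating sparse random matrices by Grothendieck's theorem and a union bound over signs follows [GV, LLV].

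There are two main new ingredients. The first is a fixed point criterion that compares the two halves of a relator and is valid in every Banach space. It replaces the quadratic form and the harmonic cocycles of [O2]. The second is a martingale decomposition along the relator. It makes the errors summable, and it lets overlapping cyclic shifts of one relator count as separate samples. This is the source of the factor $1/l$.

## 2. A fixed point criterion

Let $F$ be the free group of rank $n$, and let $S$ be its alphabet of $2n$ letters. For $k\ge1$, let $W_k$ be the set of reduced words of length $k$. Then
$$q^k\le|W_k|=(q+1)q^{k-1}\le\tfrac43q^k.$$
Each $w\in W_j$ has $q^b$ extensions in $W_{j+b}$. Write $w_{\le j}$ for the prefix of $w$ of length $j$. Let $C_l$ be the set of cyclically reduced words of length $l$.

Fix an integer $m$ with $6\le m\le l/10$. Given an affine isometric action of $F$ on $X$, with linear part $\pi$, and a point $x\in X$, put
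$$\delta(x)=\max_{|g|\le m}\|gx-x\|.$$
By the triangle inequality, $\|gx-x\|\le i\,\delta(x)$ whenever $i$ is an integer and $|g|\le im$.

For $w\in W_j$ and $L\ge j$, define
$$B_L(w)=\text{the average of }w'x\text{ over all extensions }w'\in W_L\text{ of }w.$$
Affine maps commute with averages. Hence the point $w^{-1}B_L(w)$ depends only on $L-j$ and the last letter of $w$.

Let $\Omega$ be a finite multiset of words in $C_l$. For $a\in W_m$, let $\Omega_a$ consist of the members of $\Omega$ that begin with $a$.

**Definition.** The multiset $\Omega$ is *$(L,\varepsilon)$-balanced for $X$* if every $\Omega_a$ is nonempty and
$$\Big\|\frac1{|\Omega_a|}\sum_{r\in\Omega_a}r_{\le L}\,x-B_L(a)\Big\|\le\varepsilon\,\delta(x)$$
for every affine isometric action of $F$ on $X$, every $x\in X$ and every $a\in W_m$.

If $r=ac\in C_l$ with $|a|=m$, put $r^*=a^{-1}c^{-1}$. This is a cyclic shift of $r^{-1}$, and $r\mapsto r^*$ is an involution of $C_l$. Set
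$$\Omega^*=\{r^*:r\in\Omega\},\qquad L^+=\lceil(l+m)/2\rceil,\qquad L^-=\lfloor(l+m)/2\rfloor.$$

**Lemma 1.** *Let $\Gamma$ be a quotient of $F$ in which all words of $\Omega$ are trivial, and let $\varepsilon<1/12$. Suppose that $\Omega$ is $(L^+,\varepsilon)$-balanced for $X$ and that $\Omega^*$ is $(L^-,\varepsilon)$-balanced for $X$. Then $\Gamma$ has $(F_X)$.*

*Proof.* Fix an affine isometric action of $\Gamma$ on $X$ and a point $x$. Put $\eta=2\varepsilon\delta(x)$. We construct a point $x'$ with $\delta(x')\le6\eta$.

Write $r\in\Omega_a$ as $auv$, where $|u|=L^+-m$ and $|v|=L^--m$. In $\Gamma$ we have
$$r_{\le L^+}=au=v^{-1}=a\cdot(r^*)_{\le L^-}.$$
Apply this identity to $x$ and average over $\Omega_a$. Since $(\Omega_a)^*=(\Omega^*)_{a^{-1}}$, the two hypotheses give
$$\|B_{L^+}(a)-aB_{L^-}(a^{-1})\|\le\eta.$$
We can write $B_{L^+}(a)=ay_s$, where $y_s$ depends only on the last letter $s$ of $a$. Likewise, $y'_t:=aB_{L^-}(a^{-1})$ depends only on the first letter $t$ of $a$. Thus
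$$\|ay_s-y'_t\|\le\eta\quad\text{for all }a\in W_m\text{ with first letter }t\text{ and last letter }s.\tag{1}$$

Let $g,g'\in W_j$, where $1\le j\le m-1$, have last letters $s,s'$. Since $|S|\ge4$, there is $w\in W_{m-j}$ such that $wg$ and $wg'$ are both reduced. Apply (1) to these two words and cancel the isometry $w$. This gives
$$\|gy_s-g'y_{s'}\|\le2\eta.\tag{2}$$

Fix $s_0\in S$ and put $y=s_0y_{s_0}$. The case $j=1$ of (2) gives $\|sy_s-y\|\le2\eta$ for all $s\in S$. Given $h,h'\in W_j$ with $1\le j\le m-2$, choose $s$ such that $hs$ and $h's$ are reduced. Then
$$\|hy-h'y\|\le\|hy-hsy_s\|+\|hsy_s-h'sy_s\|+\|h'sy_s-h'y\|\le6\eta.$$
Every nontrivial element of $F$ of even length at most $2m-4$ has the form $h^{-1}h'$ for such a pair. Since $m+2\le2m-4$, every element of even length at most $m+2$ moves $y$ by at most $6\eta$.

Put $x'=\frac12(y+s_0y)$, and let $|g|\le m$. If $|g|$ is even, compare $gy$ with $y$, and $gs_0y$ with $s_0y$. If $|g|$ is odd, compare $gy$ with $s_0y$, and $gs_0y$ with $y$. Each of these distances is at most $6\eta$. Hence
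$$\delta(x')\le6\eta=12\varepsilon\,\delta(x).$$

The point $x'$ is a convex combination of points $gx$ with $|g|\le l$, so $\|x'-x\|\le l\,\delta(x)$. Since $12\varepsilon<1$, iterating $x\mapsto x'$ gives a Cauchy sequence along which $\delta\to0$. Its limit is a fixed point. ∎

## 3. Preliminaries

From now on $l$ is large, and **the $N$ relators are independent and uniform in $C_l$**. This is enough for our theorems. Given its size, the set of distinct sampled words is uniformly distributed, so it can be extended to a uniformly random $N$-element set. Fixed point properties pass to quotients.

**Lemma 2.** *Put $\kappa=3q^{-2l/5}$. If $r$ is uniform in $C_l$, $1\le P\le3l/5$ and $w\in W_P$, then*
$$\frac{1-\kappa}{|W_P|}\le\mathbb P(r_{\le P}=w)\le\frac{1+\kappa}{|W_P|}.$$

*Proof.* Let $Q$ be the $S\times S$ matrix with entries $Q_{st}=\mathbf 1[t\ne s^{-1}]$. Let $\Pi$ be the matrix with all entries $1/(q+1)$, and let $V$ be the permutation matrix of $s\mapsto s^{-1}$. Then $Q=(q+1)\Pi-V$, so $Q^k=q^k\Pi+(-1)^k(V^k-\Pi)$. Therefore
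$$\Big|(Q^k)_{st}-\frac{q^k}{q+1}\Big|\le1.\tag{3}$$

The number of words of $C_l$ that begin with $w$ is $(Q^{l-P+1})_{st}$, where $s$ is the last letter of $w$ and $t$ is the first. By (3), this number is within $1$ of $q^l/|W_P|$. Summing the case $P=1$ shows that $|C_l|$ is within $q+1$ of $q^l$. Both relative errors are at most $\frac43q^{-2l/5}$, and the claim follows. ∎

For a finite real matrix $A$, define
$$\|A\|_\square=\max\Big\{\sum_{g,h}A_{gh}e_ge'_h:\ e_g,e'_h\in\{\pm1\}\Big\}.$$
We use the factorisation form of Grothendieck's theorem [P2, Theorem 2.1], together with the fact that the real Grothendieck constant is less than $2$. It says that there are probability vectors $\alpha$ on the rows and $\alpha'$ on the columns such that
$$\Big|\sum_{g,h}A_{gh}u_gv_h\Big|\le2\|A\|_\square\Big(\sum_g\alpha_gu_g^2\Big)^{1/2}\Big(\sum_h\alpha'_hv_h^2\Big)^{1/2}\tag{4}$$
for all real vectors $u,v$.

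**Lemma 3.** *Suppose that $\sum_{g,h}|A_{gh}|\le1$ and $\|A\|_\square\le t/2$. If $\varphi_g\in X^*$ and $\zeta_h\in X$ all have norm at most $1$, then*
$$\Big|\sum_{g,h}A_{gh}\,\varphi_g(\zeta_h)\Big|\le2\Delta_X(t).$$

*Proof.* Put $\rho_g=\alpha_g+\sum_h|A_{gh}|$ and $\rho'_h=\alpha'_h+\sum_g|A_{gh}|$. Each of $\rho,\rho'$ has total mass at most $2$. An index of weight zero corresponds to a zero row or column, which we delete.

Let $U_{gh}=A_{gh}/\sqrt{\rho_g\rho'_h}$. By (4), $\|U\|_{2\to2}\le t$. By Cauchy–Schwarz,
$$\sum_{g,h}|U_{gh}u_gv_h|\le\Big(\sum_{g,h}|A_{gh}|\frac{u_g^2}{\rho_g}\Big)^{1/2}\Big(\sum_{g,h}|A_{gh}|\frac{v_h^2}{\rho'_h}\Big)^{1/2}\le\|u\|_2\|v\|_2.$$
So $U$ is admissible in the definition of $\Delta_X(t)$. The sum to be estimated equals
$$\sum_g\sqrt{\rho_g}\,\varphi_g\Big(\sum_hU_{gh}\sqrt{\rho'_h}\,\zeta_h\Big).$$
Its absolute value is at most $\sqrt2\cdot\Delta_X(t)\cdot\sqrt2$. ∎

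## 4. The main estimate

**Proposition 4.** *Let $m=m(l)$ be an integer with $30\le m\le l/10$, and suppose that $Nl\ge q^{l/4+4m}$. Then a.a.s. the random group has $(F_X)$ simultaneously for all $X$ satisfying*
$$\sum_{i=1}^{\lfloor l/m\rfloor}i\,\Delta_X(q^{-im/8})<\frac1{48}.\tag{5}$$

*Proof.* Put $J=\lfloor l/(10m)\rfloor\ge l/(20m)$. For a relator $r$ and $0\le t<J$, let $r^{(t)}$ be the cyclic shift of $r$ that starts at position $tm+1$. Let $\Omega$ be the multiset of all these shifts. Its size is
$$M=NJ\ge\frac{q^{l/4+4m}}{20m}.\tag{6}$$

The map $r\mapsto\tilde r:=(r^{(J-1)})^*$ is a bijection of $C_l$, and $(r^{(t)})^*=\tilde r^{(J-1-t)}$. So $\Omega^*$ has the same law as $\Omega$. By Lemma 1, it suffices to prove the following for each $L\in\{L^+,L^-\}$: a.a.s., for every $X$, the multiset $\Omega$ is $(L,\varepsilon_X)$-balanced for $X$, where $\varepsilon_X$ is four times the sum in (5).

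Fix such an $L$, and note that $L\le0.56\,l$. The first $L$ letters of each $r^{(t)}$ lie among the first
$$P:=(J-1)m+L\le3l/5$$
letters of $r$. For a word $w$, let $\nu(w)$ be the proportion of members of $\Omega$ that begin with $w$.

**Step 1: every short prefix occurs often.** Let $a\in W_m$. Then $\nu(a)$ is an average of $N$ independent $[0,1]$-valued variables, one for each relator. Each $r^{(t)}$ is uniform in $C_l$, so Lemma 2 gives $\mathbb E\,\nu(a)\ge0.7\,q^{-m}$. By Hoeffding's inequality,
$$\mathbb P\big(\nu(a)<\tfrac12q^{-m}\big)\le\exp(-0.08\,Nq^{-2m})\le\exp(-0.08\,q^{l/4}/l).$$
Hence a.a.s.
$$\nu(a)\ge\tfrac12q^{-m}\qquad\text{for all }a\in W_m.\tag{7}$$

**Step 2: the error matrices.** Put $I=\lceil L/m\rceil-1$, so that $Im<L$. For $1\le i\le I+1$, put $k_i=\max\{m,\,L-(i-1)m\}$. Then
$$L=k_1>k_2>\dots>k_{I+1}=m.$$

Fix $1\le i\le I$, and write $k=k_i$, $j=k_{i+1}$ and $b=k-j$. We have
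$$k=L-(i-1)m,\qquad1\le b\le m\le j,\qquad L-j\le im.$$
For $w\in W_k$, put
$$\sigma(w)=\nu(w)-q^{-b}\nu(w_{\le j}).$$

For $a\in W_m$, define a matrix $A=A^{i,a}$ with rows $g\in W_{\lceil k/2\rceil}$ and columns $h\in W_{\lfloor k/2\rfloor}$ by
$$A_{gh}=\begin{cases}\sigma(gh)&\text{if }gh\text{ is reduced and begins with }a,\\0&\text{otherwise.}\end{cases}$$
Since $j\ge m$,
$$\sum_{g,h}|A_{gh}|\le2\nu(a).\tag{8}$$

**Step 3: the error matrices are small.** We claim that a.a.s.
$$\|A^{i,a}\|_\square\le\lambda_i:=\tfrac12q^{-m-im/8}\qquad\text{for all }1\le i\le I,\ a\in W_m.\tag{9}$$

Fix $i$, $a$ and signs $e_g,e'_h$. Define $\Phi:W_k\to[-1,1]$ by $\Phi(gh)=e_ge'_h$ if $gh$ begins with $a$, and $\Phi(gh)=0$ otherwise. For $w\in W_j$, let $\overline\Phi(w)$ be the average of $\Phi$ over the extensions of $w$ in $W_k$. Then
$$M\sum_{g,h}A_{gh}e_ge'_h=\sum_r\sum_{t=0}^{J-1}\Big(\Phi\big(r^{(t)}_{\le k}\big)-\overline\Phi\big(r^{(t)}_{\le j}\big)\Big),\tag{10}$$
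where $r$ runs over the $N$ relators. This quantity depends only on their prefixes of length $P$.

Suppose first that these prefixes are independent and exactly uniform in $W_P$. Order the terms of (10) by relator, and then by $t$. For the term $(r,t)$, condition on the earlier relators and on the first $tm+j$ letters of $r$.

This conditioning determines all earlier terms, because $(t-1)m+k\le tm+j$. The next $b$ letters of $r$ are uniform among the $q^b$ reduced continuations. So the term $(r,t)$ has conditional mean zero, and conditionally it lies in an interval of length $2$. By the Azuma–Hoeffding inequality, (10) exceeds $M\lambda_i$ with probability at most $\exp(-M\lambda_i^2/2)$.

By Lemma 2, passing to the true law of the prefixes multiplies probabilities by at most $(1+\kappa)^N\le e^{\kappa M}$. Since $m\le l/10$ and $im\le0.56\,l$, we have
$$\lambda_i^2\ge\tfrac14q^{-0.34\,l}\ge4\kappa.$$
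The true probability is therefore at most $\exp(-M\lambda_i^2/4)$.

Put $E_i=q^{l/4+m-im/4}$, so that $E_i\ge q^{l/10}$. By (6) and $m\ge30$,
$$\frac{M\lambda_i^2}4\ge\frac{q^m}{320\,m}\,E_i\ge4E_i.$$
On the other hand, $L\le(l+m+1)/2$ gives
$$\frac{k+1}2\le\frac l4+\frac{3(m+1)}4-\frac{im}2\le\frac l4+m-\frac{im}4.$$
So the total number of rows and columns of $A$ is at most $\frac83q^{(k+1)/2}\le3E_i$. A union bound over the signs gives
$$\mathbb P\big(\|A^{i,a}\|_\square>\lambda_i\big)\le2^{3E_i}e^{-4E_i}\le\exp(-q^{l/10}).$$
There are at most $2lq^m$ pairs $(i,a)$. This proves (9).

**Step 4: balance.** Assume (7) and (9). These events do not involve $X$. Fix $X$, an affine isometric action of $F$ on $X$, a point $x$ and a word $a\in W_m$. For $m\le k\le L$, put
$$Y_k=\frac1{\nu(a)}\sum_{w\in W_k,\ w_{\le m}=a}\nu(w)\,B_L(w).$$
Then $Y_m=B_L(a)$, and $Y_L$ is the average of $r_{\le L}x$ over $r\in\Omega_a$. We must bound $\|Y_L-Y_m\|$.

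Take $i,k,j,b$ as in Step 2. For $w'\in W_j$, the point $B_L(w')$ is the average of $B_L(w)$ over the extensions $w\in W_k$ of $w'$. Also, $\sigma$ sums to zero over these extensions. These two facts give, in turn,
$$\nu(a)(Y_k-Y_j)=\sum_w\sigma(w)B_L(w)=\sum_w\sigma(w)\big(B_L(w)-w_{\le j}\,x\big),\tag{11}$$
where $w$ runs over the words of $W_k$ that begin with $a$.

Write $w=gh$ as in Step 2. Since $k\ge2b$, we can write $h=h'z$ with $|z|=b$, where $h'$ may be empty. Then $w_{\le j}=gh'$ and $B_L(w)=gh'B_{L-j}(z)$. Consequently
$$B_L(w)-w_{\le j}\,x=\pi(g)\zeta_h,\qquad\text{where }\zeta_h=\pi(h')\big(B_{L-j}(z)-x\big).$$
The vector $\zeta_h$ does not depend on $g$. Since $L-j\le im$, it satisfies $\|\zeta_h\|\le i\,\delta(x)$.

For a norm-one functional $\varphi\in X^*$, equation (11) now reads
$$\varphi(Y_k-Y_j)=2\sum_{g,h}\frac{A_{gh}}{2\nu(a)}\,(\varphi\circ\pi(g))(\zeta_h).$$
By (8), the absolute values of the entries of $A/(2\nu(a))$ sum to at most $1$. By (7) and (9), this matrix has $\|\cdot\|_\square$-norm at most $\frac12q^{-im/8}$. Lemma 3 gives
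$$\|Y_{k_i}-Y_{k_{i+1}}\|\le4i\,\Delta_X(q^{-im/8})\,\delta(x).$$
Summing over $1\le i\le I$ yields $\|Y_L-Y_m\|\le\varepsilon_X\delta(x)$, as required. ∎

## 5. Proofs of Theorems A and B

In both proofs we take
$$m=\min\big\{\lfloor\tfrac14\log_qD\rfloor,\ \lfloor l/10\rfloor\big\}.$$
When $D\ge q^{120}$ and $l\ge300$, the hypotheses of Proposition 4 hold.

*Proof of Theorem A.* If $X$ is an $L^p$-space with $2\le p<\infty$, then
$$\Delta_X(t)\le t^{2/p}.$$
Indeed, an admissible matrix $U$ has norm at most $1$ on $\ell^2(L^\infty)$ and at most $t$ on $\ell^2(L^2)$. Complex interpolation gives the bound on complex $\ell^2(L^p)$, and hence on its real subspace.

So if $2\le p\le(m\log q)/16$, the sum in (5) is at most
$$\sum_{i\ge1}i\,q^{-im/(4p)}\le\sum_{i\ge1}i\,e^{-4i}=\frac{e^{-4}}{(1-e^{-4})^2}<0.02<\frac1{48}.$$
Proposition 4 gives $(F_{L^p})$ for all these $p$ simultaneously.

Since $(30\log3)/16>2$, this range contains $p=2$, and we obtain property (T). Property (T) implies $(F_{L^p})$ for $1\le p\le2$, by [BFGM, Theorem 1.3] and [BGM, Corollary D].

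Finally, $N\le q^l$ gives $120\le\log_qD\le0.8\,l$ for large $l$. Both terms in the definition of $m$ are then at least $\frac19\log_qD$. Hence $(m\log q)/16\ge(\log D)/150$.

For the two special cases, note that $D\sim l$ at density $1/4$, and that $D\ge q^{(d-1/4)l}$ at density $d>1/4$. ∎

*Proof of Theorem B.* By Proposition 4, it suffices to show that
$$\sum_{1\le i\le l/m}i\,f(q^{-im/8})\longrightarrow0.$$
In both cases $m\to\infty$, so each individual term tends to $0$.

In case 1, the ratio $l/m$ is bounded, so the number of terms is bounded. In case 2, the $i$-th term is at most $i\,f(2^{-i})$, and dominated convergence applies. ∎

## 6. Spaces of nontrivial type

Near density $1/2$, the two halves of a relator can be controlled by the law of large numbers in $X$, with no spectral input. Let $K$ and $d$ be as in Theorem C. Put $m=\lfloor l/(8K)\rfloor$, so that $N=\lfloor q^{dl}\rfloor\ge q^{l/2-m}$ for large $l$. Let $\Omega$ consist of the $N$ independent relators, without shifts.

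**Proposition 5.** *Let $L\in\{L^+,L^-\}$. Then a.a.s., for every Banach space $X$, the multiset $\Omega$ is $(L,\,8\tau_X(K)+6/l)$-balanced for $X$.*

*Proof.* **Step 1: grouping the relators.** Put $j=L-2m$ and $\mu=N/|W_j|$. Then $\mu\ge\frac34q^{(m-1)/2}$, which grows exponentially in $l$. Put $H=\lfloor(1-l^{-2})\mu/K\rfloor$.

By Lemma 2, the number of relators beginning with a given $w\in W_j$ is binomial, with mean between $(1-\kappa)\mu$ and $(1+\kappa)\mu$. Since $\kappa=o(l^{-2})$, Chernoff's inequality and a union bound show that a.a.s. all these numbers lie between $KH$ and $(1+l^{-2})\mu$.

Condition on the length-$j$ prefixes of all relators, and assume that this event holds. For each $w\in W_j$, keep the first $KH$ relators that begin with $w$, in the order of sampling. Divide them into $H$ consecutive *packets* of size $K$. Every $\Omega_a$ is nonempty, and at most a fraction $3l^{-2}$ of it has been discarded.

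**Step 2: the packets are well distributed.** For $s\in S$, let
$$Z_s=\{z\in W_{2m}:sz\text{ is reduced}\},\qquad|Z_s|=q^{2m}.$$
Consider a packet whose common prefix $w$ ends in $s$. The next $2m$ letters of its $K$ relators form a tuple $(z_1,\dots,z_K)\in Z_s^K$. Under our conditioning, the tuples of different packets are independent. By Lemma 2, applied with $P=j$ and $P=L$, each possible value has probability at most
$$\Big(\frac{1+\kappa}{1-\kappa}\Big)^Kq^{-2mK}\le\tfrac32\,q^{-2mK}.$$

For $a\in W_m$ and $s\in S$, let $\mathcal P_{a,s}$ be the set of packets whose prefix $w$ begins with $a$ and ends in $s$. By (3) and $m\le l/800$,
$$|\mathcal P_{a,s}|\ge q^{j-m-2}\ge q^{l/3},\qquad\text{whereas}\qquad q^{2mK}\le q^{l/4}.$$
By Chernoff's inequality, a given tuple occurs more than $2|\mathcal P_{a,s}|q^{-2mK}$ times in $\mathcal P_{a,s}$ with probability at most $\exp(-q^{l/12}/18)$. There are only exponentially many choices of $a$, $s$ and the tuple. So a.a.s., for all $a$ and $s$, the empirical distribution of the tuples in $\mathcal P_{a,s}$ is at most twice the uniform distribution on $Z_s^K$. Assume that this holds.

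**Step 3: balance.** Fix $X$, an affine isometric action of $F$ on $X$, a point $x$ and a word $a\in W_m$. For $z\in W_{2m}$, put $\xi_z=zx-x$, so that $\|\xi_z\|\le2\delta(x)$. Let $\bar\xi_s$ be the average of $\xi_z$ over $Z_s$.

For a packet in $\mathcal P_{a,s}$ with prefix $w$ and tuple $(z_1,\dots,z_K)$,
$$\Big\|\frac1K\sum_iwz_ix-B_L(w)\Big\|=\Big\|\frac1K\sum_i(\xi_{z_i}-\bar\xi_s)\Big\|.$$
By Step 2, the average of this quantity over $\mathcal P_{a,s}$ is at most twice its expectation for independent uniform $z_i\in Z_s$. By the standard symmetrisation inequality, that average is therefore at most
$$4\,\mathbb E\Big\|\frac1K\sum_i\epsilon_i\xi_{z_i}\Big\|\le8\,\tau_X(K)\,\delta(x).$$

Each extension $w\in W_j$ of $a$ carries exactly $H$ packets, and the average of $B_L(w)$ over these extensions is $B_L(a)$. So the average of $r_{\le L}x$ over the retained members of $\Omega_a$ is within $8\tau_X(K)\delta(x)$ of $B_L(a)$.

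All the points $r_{\le L}x$ lie within $l\,\delta(x)$ of $x$. Restoring the discarded relators thus changes the average by at most $3l^{-2}\cdot2l\,\delta(x)=6\delta(x)/l$. ∎

*Proof of Theorem C.* The multisets $\Omega$ and $\Omega^*$ have the same law. If $\tau_X(K)\le1/100$, then
$$8\tau_X(K)+6/l\le0.08+6/l<1/12$$
for large $l$. Apply Proposition 5 and Lemma 1. ∎

**Corollary 6.** *For a Banach space $X$, the following are equivalent.*

1. *$X$ has nontrivial type.*
2. *At some density $d<1/2$, the random group a.a.s. has $(F_Y)$ for all Banach spaces $Y$ finitely representable in $X$.*

*Proof.* If $Y$ is finitely representable in $X$, then $\tau_Y\le\tau_X$. So (1) implies (2) by Theorem C.

If $X$ has trivial type, then $\ell^1$ is finitely representable in $X$ [P3]. For any countably infinite group $\Gamma$, the same then holds for $Y=\{u\in\ell^1(\Gamma):\sum u=0\}$. Left translation gives an affine isometric action of $\Gamma$ on the parallel hyperplane $\{\sum u=1\}$, and this action has no fixed point. Random groups at $d<1/2$ are a.a.s. infinite, so (2) fails. ∎
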